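\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\G}{\mathbf G}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\Oc}{\mathcal O}\newcommand{\Lc}{\mathcal L}\newcommand{\Hc}{\mathcal H}
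\newcommand{\Ec}{\mathcal E}\newcommand{\Gc}{\mathcal G}
\newcommand{\gf}{\mathfrak g}\newcommand{\hf}{\mathfrak h}\newcommand{\sfr}{\mathfrak s}
\newcommand{\Sf}{\mathfrak S}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Reg}{Reg}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Swan}{Swan}

\title{A uniform open image theorem for exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the adelic monodromy group of an arbitrary family of exponential sums contains a principal congruence subgroup whose level depends only on the number of variables and the degrees, and not on the characteristic $p$. So the integral $\ell$-adic monodromy groups are maximal outside a fixed finite set of primes $\ell$, and have bounded level at the others. Statements of this kind were known for each $p$ separately, by Cadoret--Hui--Tamagawa and B\"ockle--Gajda--Petersen, and uniformly in $p$ for Kloosterman sums and large $\ell$, by Perret-Gentil. The proof requires no knowledge of the Zariski closure. It rests on a uniform bound for the torsion in the cohomology of exponential sums.
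\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Families of exponential sums}

Let $q$ be a power of a prime $p$, and put $e_q(x)=\exp(2\pi i\tr_{\F_q/\F_p}(x)/p)$. The Kloosterman sums and the Birch sums
\[\sum_{x_1\cdots x_n=u}e_q(x_1+\dots+x_n),\qquad \sum_{x\in\F_q}e_q(x^3+ux),\]
seen as functions of $u$, are two instances of the following construction.

\begin{definition}
A \emph{family} consists of morphisms $X\xrightarrow{f}U\to S$ and $g:X\to\A^1$ of separated schemes of finite type over $\Z$, where $U\to S$ is smooth with geometrically connected fibres. A point $s\in S(\F_q)$ gives the sums
\begin{equation}\label{eq:sums}
\sum_{x\in X_u(\F_q)}e_q(g(x))\qquad(u\in U_s(\F_q)).
\end{equation}
\end{definition}

The base $S$ is there to express uniformity. For example, let $S$ be the space of polynomials $g(x_1,\dots,x_n,u_1,\dots,u_m)$ of degree at most $d$, with $U=\A^m_S$ and $X=\A^{n+m}_S$. A constant that depends on this family depends only on $n$, $m$ and $d$. Sums twisted by $\chi(h(x))$, for a multiplicative character $\chi$ of fixed order $k$, are direct summands of those on the cover $y^k=h(x)$, and are therefore covered too.

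\subsection{Monodromy groups}

Let $s\in S(\Fp)$. We write $\pi=\pi_s$ for the absolute Galois group of the function field of $U_s$, and $\bar\eta$ for a geometric generic point. For a prime $\ell\ne p$ and a nontrivial character $\psi:\F_p\to\Ql^\times$, let
\[V_\psi=\text{the semisimplification of }\bigoplus_jH^j_c(X_{\bar\eta},\Lc_{\psi(g)})\]
as a representation of $\pi$. Its dimension is at most an integer $n$ depending only on the family \cite{Kat01}.

By the work of Deligne \cite{Del80}, the Zariski closure of the image of $\pi$ governs the distribution of the sums \eqref{eq:sums} in $\C$. Katz computed it for many families \cite{Kat88,Kat90}. The sums also lie in $\Z[\zeta_p]$, and their distribution modulo ideals is governed by the image itself, through Chebotarev's theorem. For this reason one wants to know how far the image is from filling its Zariski closure, with bounds that allow $p$ to vary.

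\subsection{Integral monodromy groups}

The tautological character $\F_p\to\Z[\zeta_p]^\times$ gives a $\Q(\zeta_p)\otimes\Q_\ell$-linear representation $V_\ell$ such that $V_\ell\otimes_{\Q_\ell}\Ql=\bigoplus_\psi V_\psi$. An \emph{integral form} is a finitely generated, $\pi$-stable $\Z[\zeta_p]\otimes\Z_\ell$-submodule $L_\ell\subset V_\ell$. We do not ask that it span $V_\ell$, so it may select one cohomological degree, one constituent or one prime above $\ell$.

Let $\Gamma_\ell\le\GL(L_\ell)$ be the image of $\pi$. Let $\G_\ell$ be its Zariski closure over $\Q_\ell$, where $L_\ell$ is seen as a $\Z_\ell$-module. The identity component $\G_\ell^0$ is semisimple \cite[1.3.9]{Del80}, and we write $\widetilde\G_\ell$ for its simply connected cover. The \emph{principal congruence subgroup of level $N$} is
\[K_\ell(N)=\text{the image in }\GL(L_\ell)\text{ of }\{y\in\widetilde\G_\ell(\Q_\ell):(y-1)L_\ell\subset NL_\ell\}.\]
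A subgroup of $\widetilde\G_\ell(\Q_\ell)$ is \emph{hyperspecial} if it is the group of $\Z_\ell$-points of a semisimple model. Such a subgroup is maximal compact.

\begin{theorem}\label{thm:main}
For every family there is an integer $N\ge1$ with the following property. Let $p$ be any prime, let $s\in S(\Fp)$, and let $(L_\ell)_{\ell\ne p}$ be integral forms. Then the image of $\pi_s$ in $\prod_{\ell\ne p}\GL(L_\ell)$ contains
\[\prod_{\ell\ne p}K_\ell(N).\]
Moreover, if $\ell\nmid Np$, the stabilizer of $L_\ell$ in $\widetilde\G_\ell(\Q_\ell)$ is hyperspecial.
\end{theorem}

\begin{example}
Consider the Birch sums with $p>7$. They are real, and the Zariski closure on each $V_\psi$ is $\SL_2$ \cite{Kat87}. Wild inertia at infinity acts on $V_{\psi^a}$ by two characters $\omega^{\pm a}$ of order $p$, which inertia exchanges. Hence all reductions are absolutely irreducible, and the representation is defined over the completions of $\Z[\zeta_p+\zeta_p^{-1}]$. The adjoint representations for $a\in\F_p^\times/\pm1$ are pairwise distinct, so $\G_\ell$ is the full restriction of scalars of $\SL_2$. By Theorem \ref{thm:main}, the monodromy group, as a subgroup of
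\[\SL_2\Big(\Z[\zeta_p+\zeta_p^{-1}]\otimes\prod_{\ell\ne p}\Z_\ell\Big),\]
contains every matrix congruent to $1$ modulo an absolute constant.
\end{example}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Suppose that $L_\ell$ is attached to a prime of degree $1$, and that the Zariski closure is $G=\SL_r$ or $\Sp_r$ in its standard representation. Then $\Gamma_\ell$ is conjugate to $G(\Z_\ell)$ as soon as $\ell\nmid N$. This is the form in which the large sieve uses monodromy.
\item One cannot bound the index instead of the level. The involution $x\mapsto u/x$ shows that the Kloosterman sheaf of rank $2$ has dihedral monodromy modulo $2$. The index of $\Gamma_2$ therefore grows exponentially with $p$.
\item The proof uses compactness and gives no explicit value for $N$. We do not treat multiplicative characters of unbounded order.
\end{enumerate}
\end{remarks}

\begin{notation}
A positive integer is \emph{bounded} if it is at most a constant depending on the family and on parameters that have been fixed, but not on $p$, $s$, $\ell$ or $\psi$. We write $\ell\gg1$ or $p\gg1$ when the prime exceeds such a constant.
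\end{notation}

\section{Existing results and heuristics}

\subsection{Fixed characteristic}
For Kloosterman sheaves, Gabber proved maximality at the primes of degree $1$ that are large in terms of $p$ and the rank \cite[Chapter 12]{Kat88}. For general compatible systems, Larsen \cite{Lar95} obtained a set of primes of density $1$. Cadoret, Hui and Tamagawa \cite{CHT17} reached all large $\ell$ for smooth proper families. B\"ockle, Gajda and Petersen \cite{BGP19} proved adelic openness for compatible systems over a global function field. In each case, the exceptional primes and the level depend on the system, hence on $p$.

\subsection{Kloosterman sheaves}
Perret-Gentil \cite{PG18} removed the dependence on $p$ for Kloosterman sheaves, when $\ell$ is large in terms of the rank and under coprimality conditions on $p$ and the residue degree.\footnote{If the rank is odd and the residue degree is even, complex conjugation lies in the decomposition group and carries the sheaf to its dual. The group is then unitary, so this case must be excluded from the statement in \cite{PG18}. Taking the Zariski closure over $\Q_\ell$ accounts for it, and for the subfields that occur when the coprimality conditions fail.} His proof combines the regular unipotent element at $0$ and the explicit inertia at $\infty$ with the classification of maximal subgroups of classical groups. It is tied to these local data, and it says nothing at small $\ell$.

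In his later work on the large sieve \cite{PGa} and on the linear independence of Frobenius angles \cite{PGb}, the constants for other families of additive character sums, Birch sums included, still depend on $p$. The reason is the lack of a uniform monodromy theorem.

\subsection{The case $g=0$}
Suppose that $g=0$ and $S=\operatorname{Spec}\Z$. For large $p$ the monodromy group is then the closure of a fixed subgroup of $\GL_n(\Z)$, and strong approximation \cite{MVW84,Nor87} applies. When $g\ne0$ there is in general no such subgroup, since even the dimension of $\G_\ell$ grows with $p$. What remains independent of $p$ is the integral \emph{cohomology}, and our argument uses only this and the local monodromy.

\section{Strategy and separation theorem}

\subsection{Separated representations}

\begin{definition}
A continuous representation of a profinite group $\pi$ on a finite-dimensional $\Ql$-vector space is \emph{$N$-separated} if the following holds. For every irreducible constituent $W$, every stable $\Zl$-lattice $\Lambda\subset W$ and every $\phi\in\End(\Lambda)$, some element of $\Zl[\pi]$ acts as $N\phi$ on $W$ and as $0$ on all constituents not isomorphic to $W$. We say \emph{uniformly separated} if this holds with a bounded integer $N$.
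\end{definition}

The property depends only on the set of constituents, and passes to subsets. The constituents of a $1$-separated representation have irreducible and pairwise non-isomorphic reductions.

\begin{lemma}\label{lem:formal}
Let $V$ be semisimple, and let $A$ be the image of $\Zl[\pi]$ in $\End(V)$.
\begin{enumerate}
\item Choose integers $1\le m_W\le m$, indexed by the constituents. Let $A^\#$ be the lattice dual to $A$ for the form $\sum_Wm_W\tr(xy\mid W)$. If $NA^\#\subset A$, then $V$ is $N$-separated. If $V$ is $N$-separated, then $m!N^2A^\#\subset A$.
\item Let $\pi'$ be an open normal subgroup of bounded index, and let $\Reg$ be the regular representation of $\pi/\pi'$. Assume that the constituents of $V$ have bounded dimension. Then $V|_{\pi'}$ is uniformly separated if and only if $V\otimes\Reg$ is.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose stable lattices $\Lambda_W$ and put $B=\prod_W\End(\Lambda_W)$. Then $A\subset B\subset B^\#\subset A^\#$ and $m!B^\#\subset B$. Being $N$-separated means that $NB\subset A$ for every choice, and this inclusion gives $NA^\#\subset B^\#$. Both claims follow.

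(2) Let $e=[\pi:\pi']$ and let $A'$ be the algebra attached to $V|_{\pi'}$. The algebra attached to $V\otimes\Reg$ is $\bigoplus_{\gamma\in\pi/\pi'}A'\gamma$. Use the regular trace forms, for which $m_W=\dim W$. The dual of this algebra is $e^{-1}\bigoplus A'^\#\gamma$, and we apply (1).
\end{proof}

\subsection{The separation theorem}

\begin{theorem}\label{thm:sep}
For every family, the following are uniformly separated:
\begin{enumerate}
\item $\bigoplus_\psi V_\psi$;
\item $\bigoplus_\psi\End(V_\psi)$;
\item $(1\oplus\End(V_\psi)\oplus\End(V_{\psi'}))^{\otimes m}$, for any $\psi,\psi'$ and a fixed $m$.
\end{enumerate}
\end{theorem}

Part (1) says that the image of $\Z_\ell[\pi]$ in $\End(V_\ell)$ contains $N$ times any order of its $\Q_\ell$-span that contains it. It is thus a uniform analogue of the isogeny theorem for abelian varieties. The number of constituents involved is not bounded.

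Section \ref{sec:coh} collects the cohomological input. In Section \ref{sec:deduction} we derive Theorem \ref{thm:main} from Theorem \ref{thm:sep} by group theory, and in Section \ref{sec:sep} we prove Theorem \ref{thm:sep}.

\subsection{Comparison with the method of Cadoret, Hui and Tamagawa}
We take from \cite{CHT17} the idea of lifting invariant tensors from characteristic $\ell$ by controlling torsion in $H^1$. There the torsion is controlled by Frobenius weights, so the constants involve Frobenius polynomials and grow with $p$. We control it instead by comparison with the topology of a complex variety.

Lifting invariants is not enough on its own: for large $\ell$, a Borel subgroup of $\SL_2(\F_\ell)$ has the same invariants of small degree as the whole group. We therefore lift \emph{eigenvectors}, subject to additional linear equations. Applied to the top exterior power of the span of the group, as in Chevalley's theorem, this recovers the span and its trace form.

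\subsection{Limits}\label{subsec:limits}
We will twice argue by contradiction along a sequence. Let $(\ell_i)$ be a sequence of primes, and fix a nonprincipal ultrafilter, to which ``almost all $i$'' refers. Call $(x_i)\in\prod_i\overline\Z_{\ell_i}$ \emph{negligible} if, for each integer $N\ge1$, we have $x_i\nmid N$ for almost all $i$. When $\ell_i$ is constant, this means that $x_i\to0$ along the ultrafilter.

The negligible sequences form a prime ideal. The quotient is a valuation ring, whose fraction field $F$ has characteristic $0$. Representations $\pi_i\to\GL_\nu(\overline\Z_{\ell_i})$ have a \emph{limit} $\prod_i\pi_i\to\GL_\nu(F)$.

\section{Torsion and local monodromy in large characteristic}\label{sec:coh}

A collection of diagrams of varieties over the fields $\Fp$ is \emph{bounded} if its members are fibres of one diagram of separated schemes of finite type over a base $S$ of finite type over $\Z$. To prove a statement for $p\gg1$, Noetherian induction lets us assume that $S$ is integral with generic characteristic $0$ and that the collection is dense in $S$, and lets us shrink $S$. We denote by $\Oc$ the ring of integers of a large enough finite extension of $\Q_\ell$.

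\subsection{Spreading out}
The next lemma is essentially in \cite[\S4.7]{Kat80}.

\begin{lemma}\label{lem:spread}
Let $S$ be integral with generic characteristic $0$, let $Y\to S$ be smooth and let $g:Y\to\A^1$. For all but finitely many $x\in\Z$, the following holds after shrinking $S$. Let $\widetilde S$ be the strict henselization at $s\in S(\Fp)$, let $\ell\ne p$, and let $\Ec$ be a lisse $\Oc$-sheaf on $Y_{\widetilde S}$.
\begin{enumerate}
\item The sheaves $R^jg_{s*}\Ec$ on $\A^1_s$ are tame at $\infty$ and lisse at $x$, with stalk $H^j(g_s^{-1}(x),\Ec)$.
\item The relative cohomology $H^j(Y,g^{-1}(x);\Ec)$ is the same over $s$ and over a geometric generic point of $\widetilde S$, functorially in $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
By generic smoothness and resolution of singularities, there is a dense open $B\subset\A^1_S$ over which $Y$ is the complement of a relative normal crossings divisor in a smooth proper $B$-scheme. After shrinking $S$, the same holds for $Y\to S$. We may also assume that $S$ is smooth over $\Z$, that $x$ is a section of $B$, and that $\PP^1_S-B$ is \'etale over $S$.

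Since the generic characteristic is $0$, every lisse sheaf is tame along these divisors by Abhyankar's lemma \cite[XIII]{SGA1}. So the higher direct images of $\Ec$ on $B_{\widetilde S}$ are lisse and commute with base change \cite[Th.\ finitude, Appendice]{Del77}. The same holds for its direct images on $\widetilde S$ from $Y$ and from $g^{-1}(x)$. Tameness at $\infty$ follows from Abhyankar's lemma on $B_{\widetilde S}$.
\end{proof}

\subsection{A uniform bound for the torsion}
Over $\C$, the cohomology attached to $e^g$ is the cohomology relative to a general fibre of $g$ (see \cite{FJ}). We need an integral \'etale version of this.

\begin{lemma}\label{lem:AS}
Let $C\to C'$ be a morphism in $D^b_c(\A^1_{\Fp},\Oc)$. Assume that the cohomology sheaves of $C$ and $C'$ are tame at $\infty$ and lisse at $x$. For every nontrivial $\psi$, the maps
\[H^j(\A^1,C\otimes\Lc_\psi)\to H^j(\A^1,C'\otimes\Lc_\psi),\qquad H^j(\A^1,x;C)\to H^j(\A^1,x;C')\]
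have isomorphic cokernels.
\end{lemma}
\begin{proof}
Let $P$ be a perverse $\Oc$-sheaf \cite{BBD82}, tame at $\infty$ and lisse at $x$. It lives in degrees $-1$ and $0$, the sheaf $\Hc^0(P)$ is punctual, and $\Hc^{-1}(P)$ has no punctual sections. Put
\[\Phi_1(P)=R\Gamma(\A^1,P\otimes\Lc_\psi),\qquad\Phi_2(P)=R\Gamma(\A^1,x;P).\]
Both vanish in positive degrees, since $\A^1$ has cohomological dimension $1$. Both vanish in degree $-1$. Indeed, $\Hc^{-1}(P)\otimes\Lc_\psi$ is totally wild at $\infty$, and a section of $\Hc^{-1}(P)$ that vanishes at $x$ is punctual. Hence $\Phi_1$ and $\Phi_2$ are exact functors to finitely generated $\Oc$-modules. The two cokernels are $\Phi_1(P)$ and $\Phi_2(P)$ for $P=\operatorname{coker}({}^p\!H^jC\to{}^p\!H^jC')$.

If $P$ is torsion, the Grothendieck--Ogg--Shafarevich formula gives both modules the same length. It is the Euler characteristic of $P$, computed with lengths, plus the length of the generic stalk. For general $P$, exactness gives $\Phi_i(P)/\ell^k=\Phi_i(P/\ell^kP)$ for all $k$. The lengths of these quotients determine the module.
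\end{proof}

Fix $M\ge1$. Given $(g,h):Y\to\A^1\times\Gm$, we write $\Lc$ for the $\Oc$-sheaf $\Lc_{\psi(g)}\otimes\Lc_{\chi(h)}$, where $\chi$ is a Kummer character with $\chi^M=1$.

\begin{proposition}\label{prop:torsion}
Consider a bounded collection of diagrams consisting of smooth varieties $Y$ and $Z$, both mapping to $\A^1\times\Gm$, and of morphisms $v_1,\dots,v_t:Z\to Y$ over $\A^1\times\Gm$. Fix $a_1,\dots,a_t\in\Z$. For $p\gg1$ and every $\ell\ne p$, the cokernel of
\[\sum_ka_kv_k^*:H^j(Y,\Lc)\to H^j(Z,\Lc)\]
has bounded rank, and its torsion is killed by a bounded integer. In particular, this holds for $H^j(Z,\Lc)$ itself.
\end{proposition}
\begin{proof}
We may assume that Lemma \ref{lem:spread} applies to $Y$ and $Z$ with the same $x$. The sheaf $\Lc_{\chi(h)}$ extends over $\widetilde S$. Apply Lemma \ref{lem:AS} to the complexes $Rg_*\Lc_{\chi(h)}$ coming from $Y$ and $Z$, then Lemma \ref{lem:spread}(2), then the comparison with singular cohomology. The cokernel is seen to be $Q\otimes\Oc$, where $Q$ is the corresponding cokernel for two fixed pairs of complex varieties and a local system with coefficients in $\Z[\zeta_M]$. There are finitely many such $Q$, and each is finitely generated.
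\end{proof}

\begin{corollary}\label{cor:conductor}
Consider a bounded collection of smooth morphisms $f:Y\to\A^1$, with maps $(g,h)$ as above. For $p\gg1$, the sheaves $R^jf_*\Lc[1/\ell]$ have a bounded number of singular points and bounded Swan conductors.
\end{corollary}
\begin{proof}
Let $P$ be a perverse cohomology sheaf of $Rf_*\Lc[1/\ell]$, and let $x$ be a general point. As above, $R\Gamma(\A^1,x;P)$ lies in degree $0$. Its dimension is $\Swan_\infty(P)+\sum_{t\in\A^1}a_t$, where $a_t$ is the total dimension of the vanishing cycles. We have $a_t\ge\Swan_t(P)$, and $a_t\ge1$ if $t$ is singular. The sum of these dimensions over all $P$ is at most $\dim H^*(Y,\Lc)+\dim H^*(Y_x,\Lc)$, which is bounded by Proposition \ref{prop:torsion}.
\end{proof}

For $f:Y\to U$ with $U$ open in $\A^1$, the Leray spectral sequence reduces to
\begin{equation}\label{eq:leray}
0\to H^1(U,R^{j-1}f_*\Lc)\to H^j(Y,\Lc)\to H^0(U,R^jf_*\Lc)\to0.
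\end{equation}
Suppose that $R^jf_*\Lc[1/\ell]$ is lisse, and let $u\in U$ be general. By generic base change, the image of $H^j(Y,\Lc)[1/\ell]$ in $H^j(Y_u,\Lc)[1/\ell]$ is then the space of invariants.

\subsection{Local monodromy}
Call a family \emph{proper} if $f$ is smooth and $(f,g):X\to U\times\A^1$ is proper.

\begin{proposition}\label{prop:local}
For a proper family and $p\gg1$, we have $V_\psi\cong H^*(X_{\bar\eta},\Lc_{\psi(g)})$ and $V_\psi^\vee\cong V_{\psi^{-1}}$. If $U$ is open in $\A^1_S$, the following also hold.
\begin{enumerate}
\item There is a bounded $M$ such that, for each $t\in\PP^1$, the elements of order prime to $p$ in the inertia group at $t$ have their eigenvalues on $V_\psi$ in $\mu_M$.
\item The wild inertia group at $t$ acts on $V_\psi$ through characters $\omega_1,\omega_2,\dots$ of order dividing $p$. It acts on $V_{\psi^a}$ through $\omega_1^a,\omega_2^a,\dots$.
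\item The set of everywhere tame constituents of $V_\psi$ does not depend on $\psi$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:spread}(1) applied to the fibres $X_u$, the complex $Rg_*\Ql\otimes\Lc_\psi$ is totally wild at $\infty$. Since $g$ is proper, $H^j_c(X_u,\Lc_{\psi(g)})=H^j(X_u,\Lc_{\psi(g)})$. By \cite[3.3.4, 3.3.5, 3.4.1]{Del80}, this group is pure of weight $j$, and the geometric monodromy acts semisimply. With Poincar\'e duality, this gives the first sentence.

By purity, the characteristic polynomials of Frobenius on $H^j$ can be read off the sums \eqref{eq:sums}. So they have coefficients in $\Q(\zeta_p)$, and $\zeta_p\mapsto\zeta_p^a$ carries those for $\psi$ to those for $\psi^a$. By \cite[Th\'eor\`eme 9.8]{Del73}, the same is true for elements of inertia. Their eigenvalues are roots of unity by the local monodromy theorem, and have degree at most $n$ over $\Q(\zeta_p)$. This gives (1). It also gives (2), because for $p>n$ a representation of dimension at most $n$ of a finite $p$-group is a sum of characters.

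For (3), let $W$ be a tame constituent of $V_\psi$, and let $\psi'$ be another character. By Corollary \ref{cor:conductor}, we can remove boundedly many points from $U_s$ so that the direct images are lisse for $\psi$ and $\psi'$. Let $u$ be a general point. By \eqref{eq:leray}, the multiplicity of $W$ in $V_\psi$ is the rank of
\[H^*(X_s,f^*W^\vee\otimes\Lc_{\psi(g)})\to H^*(X_u,f^*W^\vee\otimes\Lc_{\psi(g)}),\]
and likewise for $\psi'$. The data $(U_s,X_s,u)$ form a bounded collection. We may thus assume that Lemma \ref{lem:spread} applies to $X$ and $X_u$, and that $\PP^1_S-U$ is \'etale over $S$. Being tame, $W$ extends to $U_{\widetilde S}$ \cite[XIII, \S2]{SGA1}. Lemma \ref{lem:AS} now applies to the map above and to the zero map. It shows that the dimensions of the cokernel and of the target are the same for $\psi$ and $\psi'$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} from Theorem \ref{thm:sep}}\label{sec:deduction}

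Let $D_\ell$ be the image in $\Gamma_\ell$ of the subgroup of $\pi$ that acts trivially on $L_{\ell'}$ for all $\ell'\ne\ell$. It is closed and normal, and the adelic image contains $\prod_\ell D_\ell$. So the theorem follows from the next two propositions.

\begin{proposition}\label{prop:large}
For $\ell\gg1$, the stabilizer of $L_\ell$ in $\widetilde\G_\ell(\Q_\ell)$ is hyperspecial, and $K_\ell(1)\le D_\ell$.
\end{proposition}

\begin{proposition}\label{prop:small}
For each fixed $\ell$, there is a bounded $k$ such that $K_\ell(\ell^k)\le D_\ell$.
\end{proposition}

We drop the index $\ell$ from $L$, $\Gamma$ and $\G$, and put $\gf=\Lie\G$. Write $\gf\otimes\Ql=\bigoplus_j\hf_j$ as a sum of simple ideals. A \emph{block} $\sfr$ is the sum of a $\pi$-orbit of these ideals. The blocks are irreducible and pairwise non-isomorphic representations of $\pi$. Each block acts faithfully on some $\psi$-component of $L\otimes\Ql$, so it is a constituent of $\End(V_\psi)$.

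\subsection{Large primes}
We use two results of Larsen and Pink.

\begin{theorem}[{\cite[Theorems 0.2 and 0.5]{LP11}}]\label{thm:LP}\leavevmode
\begin{enumerate}
\item A nonabelian composition factor of a finite subgroup of $\GL_n(\Fl)$ is of Lie type in characteristic $\ell$, or has order bounded in terms of $n$.
\item Let $H$ be an adjoint simple group over $\Fl$, with $\ell\ge5$. There is an $m$, depending only on its root system, with the following property. Let $\Delta\le H(\Fl)$ be finite, and assume that each polynomial of degree at most $m$ on $\End(\Lie H)$ that vanishes on $\Delta$ vanishes on $H$. Then $H$ has a model over a finite field $\F_r$ such that $[H(\F_r),H(\F_r)]\le\Delta\le H(\F_r)$.
\end{enumerate}
\end{theorem}

For $m$ large, the hypothesis in (2) makes $\Delta$ ``sufficiently general'' in the sense of \cite{LP11}. We fix an $m\ge1$ that works for all groups of dimension at most $n^2$, and prove Proposition \ref{prop:large}.

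\subsubsection{Simple factors}
Let $\pi_j$ be the normal subgroup of elements that act by inner automorphisms on the block containing $\hf_j$. It has bounded index. We claim that for $\ell\gg1$,
\begin{equation}\label{eq:one}
(1\oplus\hf_j\oplus\hf_{j'})^{\otimes m}\text{ is a $1$-separated representation of }\pi_j\cap\pi_{j'}.
\end{equation}
Let $\sfr$ and $\sfr'$ be the two blocks. The Zariski closure of $\pi$ in $\Aut(\sfr+\sfr')$ contains the identity component, so there are finitely many possibilities for it. The representation $\sfr+\sfr'$ is faithful and self-dual. Hence the irreducible representations of $\pi/(\pi_j\cap\pi_{j'})$ occur in a bounded tensor power of $1\oplus\sfr\oplus\sfr'$. The claim follows from Theorem \ref{thm:sep}(3) and Lemma \ref{lem:formal}(2).

\subsubsection{An integral model}
Write the adjoint group of $\G^0$ as $\prod_i\Res_{E_i/\Q_\ell}H_i$, with $H_i$ absolutely simple. The indices $j$ are the pairs $(i,\tau)$ with $\tau:E_i\to\Ql$, and $\pi_j=:\pi_i$ does not depend on $\tau$. Let $\Oc_i$ and $\kappa_i$ be the ring of integers and the residue field of $E_i$. Choose a $\pi_i$-stable $\Oc_i$-lattice $\Lambda_i\subset\Lie H_i$.

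By \eqref{eq:one}, its reduction $\bar\Lambda_i$ is absolutely irreducible, and distinct $\tau$ give non-isomorphic reductions. Therefore $E_i$ is unramified, and the traces on $\bar\Lambda_i$ generate $\kappa_i$.

Scale $\Lambda_i$ so that $[\Lambda_i,\Lambda_i]$ lies in $\Lambda_i$ but not in $\ell\Lambda_i$. By irreducibility, the Lie algebra $\bar\Lambda_i$ is perfect. In bounded dimension Cartan's criterion is a first-order statement, so it holds for $\ell\gg1$, and the Killing form of $\bar\Lambda_i$ is nonzero. By irreducibility again, it is nondegenerate. Lie algebras with perfect Killing form are equivalent to adjoint group schemes with perfect Killing form \cite[Theorem 1.2]{Vas16}. So $\Lambda_i$ is the Lie algebra of a semisimple model $\Hc_i$ of $H_i$, and $\pi_i$ maps to $\Hc_i(\Oc_i)$.

\subsubsection{The image modulo $\ell$}
Let $\Delta_i$ be the image of $\pi_i$ in $\Hc_i(\kappa_i)$. By \eqref{eq:one} and Zariski density, each element of $\Hc_i(\Zl)$ acts on $(1\oplus\hf_j)^{\otimes m}$ like an element of $\Zl[\pi_i]$. Reducing, we see that Theorem \ref{thm:LP}(2) applies to $\Delta_i$. The adjoint traces lie in $\F_r$, so $\kappa_i\subset\F_r$. Comparing orders, $\Delta_i$ has bounded index in $\Hc_i(\kappa_i)$. For $\ell\gg1$ it therefore contains the simple group $\Sigma_i$ generated by the elements of $\ell$-power order.

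Let $\pi^+$ be the closed subgroup of $\pi$ generated by its pro-$\ell$ subgroups. For $\ell\gg1$ it lies in every $\pi_i$, and it maps onto each $\Sigma_i$. We claim that it maps onto $\prod_i\Sigma_i$.

If not, Goursat's lemma gives $i\ne i'$ and an isomorphism $\Sigma_i\cong\Sigma_{i'}$ compatible with $\pi^+$. Such an isomorphism comes from an isomorphism of fields and an isomorphism of algebraic groups \cite[2.2.10, 2.5.1]{GLS98}. So there are $j\ne j'$ and a $\pi^+$-equivariant isomorphism of Lie algebras between the reductions of $\hf_j$ and $\hf_{j'}$. It is unique by Schur's lemma. Since $\pi^+$ is normal, it is equivariant for $\pi_j\cap\pi_{j'}$, which contradicts \eqref{eq:one}.

\subsubsection{The $\ell$-adic image}
We follow Serre's lifting argument \cite[IV, 3.4]{Ser68}. Let $\Delta$ be the image of $\pi^+$ in $\prod\Hc_i(\Oc_i)$. Its elements congruent to $1$ modulo $\ell$ define, modulo $\ell^2$, an $\F_\ell[\prod\Sigma_i]$-submodule of $\bigoplus\bar\Lambda_i$. The summands are simple and pairwise non-isomorphic.

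Let $1+y\in\GL(\Lambda_i)$ have order $\ell$ modulo $\ell$. If $\ell\ge2n^2$, then $y^\ell\equiv0\pmod{\ell^2}$, and the binomial formula gives $(1+y)^\ell\not\equiv1\pmod{\ell^2}$. So the submodule projects nontrivially to each summand, and it is everything. Taking $\ell$-th powers, we find that $\Delta$ contains the kernel of reduction. Hence $\Delta$ is the image of $\Gc(\Z_\ell)$, where $\Gc$ is the simply connected cover of $\prod\Res_{\Oc_i/\Z_\ell}\Hc_i$.

Let $C$ be the centralizer of $\G^0$ in $\G(\Q_\ell)$, which is finite. The pairs $(y,z)\in\Gc(\Z_\ell)\times C$ whose product in $\G(\Q_\ell)$ lies in $\Gamma$ form a closed subgroup $\Theta$. We have just shown that $\Theta$ maps onto $\Gc(\Z_\ell)$. By Jordan's theorem on each $\psi$-component, there is a bounded $e$ such that the $e$-th powers in $C$ commute.

The commutators of $e$-th powers in $\Theta$ thus have trivial second component. For $\ell\gg1$ their first components generate a dense subgroup of $\Gc(\Z_\ell)$, because this group is topologically perfect and generated by pro-$\ell$ elements. So $\Gamma$ contains the image of $\Gc(\Z_\ell)$. The stabilizer of $L$ is compact and contains $\Gc(\Z_\ell)$, so they are equal. In particular $K_\ell(1)\le\Gamma$.

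\subsubsection{Independence from the other primes}
The group $K_\ell(1)$ is normal in $\Gamma$, and its simple quotients are the $\Sigma_i$. If it were not contained in $D_\ell$, some $\Sigma_i$ would be a composition factor of $\Gamma/D_\ell$. This is a quotient of the image of $\pi$ in $\prod_{\ell'\ne\ell}\GL(L_{\ell'})$. So $\Sigma_i$ would be a composition factor of a finite subgroup of $\GL_n(\overline\F_{\ell'})$ with $\ell'\ne\ell$. For $\ell\gg1$ this contradicts Theorem \ref{thm:LP}(1), since only finitely many simple groups are of Lie type in two characteristics. This proves Proposition \ref{prop:large}.\qed

\subsection{Small primes}
We now fix $\ell$, and allow the bounds to depend on it. Put
\[\gf(L)=\gf\cap\End(L),\qquad G(k)=\{y\in\G(\Q_\ell):(y-1)L\subset\ell^kL\}.\]
For $k\ge2$, the logarithm is a bijection $G(k)\to\ell^k\gf(L)$, and it is additive modulo $\ell^{2k-1}$.

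For a block $\sfr$, let $\Lambda_\sfr$ be the projection of $\gf(L)\otimes\Zl$ to $\sfr$. It is a $\pi$-stable lattice, closed under the bracket. The inertia group of $\Q_\ell$ fixes every $\psi$, so $\sfr$ has at most $n^2$ conjugates under it. Hence $\Lambda_\sfr$ is defined over a field of ramification index at most $n^2$.

\subsubsection{An element of bounded depth}

\begin{lemma}\label{lem:depth}
There is a bounded $c\ge2$ such that, for each block $\sfr$, some $\gamma\in\Gamma\cap G(2)$ acts nontrivially on $\Lambda_\sfr/\ell^c\Lambda_\sfr$.
\end{lemma}
\begin{proof}
It suffices to find, for a bounded $c$, an element $\delta\in\pi$ that acts on $\Lambda_\sfr$ trivially modulo $\ell^2$ but not modulo $\ell^c$. Indeed, we may replace $\delta$ by its pro-$\ell$ part. As $L$ is a sum of modules of rank at most $n$ over unramified rings, $\delta^{\ell^{n+1}}$ then maps to $G(2)$. It is nontrivial on $\Lambda_\sfr$ modulo $\ell^{c+n+1}$.

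Suppose there is no such bound. Take a sequence of counterexamples with $c\to\infty$ and $\nu=\dim\sfr$ constant, and let $\Gamma_F\le\GL_\nu(F)$ be the image of the limit (Section \ref{subsec:limits}). Let $\Delta_i$ be the finite group through which the $i$-th group acts on $\Lambda_\sfr/\ell^2\Lambda_\sfr$. By assumption, a sequence is trivial in $\Gamma_F$ exactly when it is trivial in almost all $\Delta_i$. So $\Gamma_F$ is the ultraproduct of the $\Delta_i$.

The Sylow $\ell$-subgroups of the $\Delta_i$ have bounded exponent, because the ramification is bounded. Their ultraproduct is a linear group of finite exponent in characteristic $0$, so it is finite by Burnside's theorem. They therefore have bounded order for almost all $i$. A finite subgroup of $\GL_\nu(\Fl)$ with Sylow $\ell$-subgroups of bounded order has an abelian subgroup of bounded index \cite{BF66}. It follows that $\Gamma_F$ is virtually solvable.

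On the other hand, a limit of irreducible $N$-separated representations is absolutely irreducible. Thus $\Gamma_F$ is irreducible, and being virtually solvable in characteristic $0$, it is virtually abelian. But for each $m$, the representation $\sfr^{\otimes m}$ has an irreducible subrepresentation of dimension greater than $m$. By Theorem \ref{thm:sep}(3), its limit is an absolutely irreducible representation of $\Gamma_F$. For large $m$ this is impossible for a virtually abelian group.
\end{proof}

\subsubsection{Normal subgroups}

\begin{lemma}\label{lem:normal}
Let $D$ be a closed normal subgroup of $\Gamma$, and let $c$ be bounded. Assume that for each block $\sfr$ there is $\gamma_\sfr\in D\cap G(2)$ such that the $\sfr$-component of $\log\gamma_\sfr$ is not in $\ell^c\Lambda_\sfr$. Then $D$ contains $G(k)$ for a bounded $k$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:sep}(2), $\gf\otimes\Ql$ is $N$-separated with $N$ bounded. Put $b=c+v_\ell(N)$ and $\alpha_\sfr=\ell^{-2}\log\gamma_\sfr\in\gf(L)$. The $\Zl[\pi]$-module generated by $\alpha_\sfr$ contains $\ell^b\Lambda_\sfr$. By faithful flatness, the $\Z_\ell[\pi]$-module generated by all the $\alpha_\sfr$ contains $\ell^b\gf(L)$.

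For $k\ge2$, the map $\ell^{-k}\log$ is an equivariant homomorphism
\[D\cap G(k)\to\gf(L)/\ell^{k-1}\gf(L).\]
It sends $\gamma_\sfr^{\ell^{k-2}}$ to $\alpha_\sfr$, so its image contains that of $\ell^b\gf(L)$. Let $y\in G(j)$ with $j\ge2b+2$, and take $k=j-b$. We get $\gamma\in D$ with $\log\gamma\equiv\log y\pmod{\ell^{2k-1}}$. Since $2k-1\ge j+1$, we have $\gamma^{-1}y\in G(j+1)$. Iterating and using that $D$ is closed, we obtain $G(2b+2)\le D$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:small}}
The element $\gamma$ of Lemma \ref{lem:depth} acts on $\sfr$ as the exponential of $\operatorname{ad}\log\gamma$. This has two consequences. First, the $\sfr$-component of $\log\gamma$ is not in $\ell^c\Lambda_\sfr$. By Lemma \ref{lem:normal} with $D=\Gamma$, we get $G(k)\le\Gamma$ for a bounded $k\ge2$. Second, there are $\alpha,\beta\in\gf(L)$ such that the $\sfr$-component of $[\alpha,\beta]$ is not in $\ell^c\Lambda_\sfr$.

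The group $G(k)$ is the image of a pro-$\ell$ subgroup of $\pi$. That subgroup acts through a finite quotient on each $\ell'$-adic $V_\psi$ with $\ell'\ne\ell$. By Jordan's theorem, there is a bounded $e$ such that its $e$-th powers commute on all of them. Hence $D_\ell$ contains the commutator of $\exp(\ell^b\alpha)$ and $\exp(\ell^b\beta)$ for $b=k+v_\ell(e)+c$. The logarithm of this commutator is $\ell^{2b}[\alpha,\beta]$ modulo $\ell^{3b-1}\gf(L)$. Its $\sfr$-component is therefore not in $\ell^{2b+c}\Lambda_\sfr$. Lemma \ref{lem:normal} with $D=D_\ell$ finishes the proof, since $K_\ell(\ell^j)\le G(j)$ for all $j$.\qed

\section{Proof of the separation Theorem \ref{thm:sep}}\label{sec:sep}

By Noetherian induction we may assume that $S$ is integral, and replace it by any integral scheme of finite type that dominates it. We may also replace $U$ by an open subset that meets all fibres. We make these changes freely.

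\subsection{Reductions}

\begin{lemma}\label{lem:pure}\leavevmode
\begin{enumerate}
\item If $S$ has generic characteristic $0$, there is a proper family $(X',g')$ over $U$ such that each constituent of $V_\psi$ occurs in $V'_\psi$.
\item If $S$ has characteristic $p$, there are a finite surjection $U'\to U$, with $U'\to S$ smooth with geometrically connected fibres, and a smooth projective $Y\to U'$, with the following property. If $\pi'\le\pi$ is the Galois group of $U'_s$, each constituent of $V_\psi|_{\pi'}$ occurs in $H^*(Y_{\bar\eta},\Ql)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X^\circ$ be a dense open subset of both $X$ and $X'$. By excision, each constituent of the compactly supported cohomology of $X$ occurs in that of $X'$, of $X-X^\circ$ or of $X'-X^\circ$. The last two have smaller dimension.

In case (1), work over the function field of $U$. Resolution of singularities gives such an $X'$ that is smooth and proper over $\A^1$. We induct on the dimension, take the disjoint union of the varieties obtained, and spread out.

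In case (2), replace $X$ by its Artin--Schreier cover and $g$ by $0$, and work over an algebraic closure of the function field. By \cite{dJ96}, some $X^\circ$ has a finite \'etale cover that is dense and open in a smooth projective variety. The cohomology of $X^\circ$ is a summand of that of its cover. We induct as before, descend to a finite extension, and spread out.
\end{proof}

\subsubsection{Tensor constructions}
The constituents of $V_\psi^\vee$ occur in a family over $U$. In case (1) we take $(X',-g')$, by Proposition \ref{prop:local}. In case (2) we take $(Y,0)$, by Frobenius reciprocity and Poincar\'e duality. Direct sums and tensor products come from disjoint unions and fibre products. Replacing $\psi$ by $\psi^a$ amounts to multiplying $g$ by a new coordinate $a$ on the base. So parts (2) and (3) of Theorem \ref{thm:sep} follow from part (1) for other families. It remains to treat $V=\bigoplus_\psi V_\psi$.

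\subsubsection{Reduction to the affine line}
We may assume that $U$ is \'etale over $\A^d_S$, of degree at most $e$, and that $d\ge1$. Let $\pi_0\ge\pi$ be the Galois group of $\A^d_s$, and let $\pi'$ be the normal core of $\pi$ in $\pi_0$. The representation $\Ind V\otimes(\Ind1)^{\otimes e}$ comes from a family over $\A^d_S$, and contains $\Ind V\otimes\Reg(\pi_0/\pi')$. Suppose it is uniformly separated. By Lemma \ref{lem:formal}(2), so is $V|_{\pi'}$, then $V\otimes\Reg(\pi/\pi')$, and then $V$. We may therefore take $U=\A^d_S$.

For given $s$ and $\ell$, the image of $\pi$ is a compact $\ell$-adic analytic group, so its Frattini subgroup is open. Apply Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou83} to the corresponding cover. It shows that restriction to a general line over $\Fp$ does not change the image. The restrictions to all lines form a single family. We may therefore assume that $U$ is open in $\A^1_S$.

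\subsection{Bases of characteristic $p$}
Take $Y\to U'$ as in Lemma \ref{lem:pure}(2). By \cite[Proposition 6.3.2]{Ber97}, we can enlarge $U'$ so that, on the geometric generic fibre of $U'\to S$, the local monodromy of the cohomology of $Y$ is unipotent for every $\ell\ne p$. In particular it is tame. We can also arrange that $\pi'$ is normal in $\pi$, that $S$ is normal, and that $U'$ is the complement of an \'etale divisor in a smooth proper curve over $S$. By the specialization theorem for the tame fundamental group (\cite[XIII, \S2]{SGA1}, \cite[\S8.17]{Kat90}), the image of $\pi'$ on $H^*(Y_{\bar\eta},\Q_\ell)$ is then independent of $s$, up to conjugacy.

So we may fix $s$. Put $T=H^*(Y_{\bar\eta},\Z_\ell)$. For all but finitely many $\ell$, the module $T$ is free, $T/\ell T$ is semisimple, and $\End_{\pi'}(T)\otimes\F_\ell=\End_{\pi'}(T/\ell T)$ \cite[Theorems 1.1 and 1.3]{CHT17}. For these $\ell$, the algebra $\End_{\pi'}(T)\otimes\Zl$ is a product of matrix algebras. By the double centralizer theorem and Nakayama's lemma, its centralizer is the image of $\Zl[\pi']$. Hence $T\otimes\Ql$ is $1$-separated. At each of the remaining primes it is $N$-separated for some $N$. Lemma \ref{lem:formal}(2) concludes this case.

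\medskip
From now on $S$ has generic characteristic $0$. We may assume that $p\gg1$, and that the family is proper by Lemma \ref{lem:pure}(1).

\subsection{Lifting eigenvectors}
Fix an even integer $b\ge2\dim X_{\bar\eta}$. Put $X^\flat=X\times\Gm^b$, and let
\[T=H^b(X^\flat_{\bar\eta},\Lc_{\psi(g)})/\text{torsion},\]
with coefficients in $\Oc$. Then $T\otimes\Ql$ is semisimple, with the same constituents as $V_\psi$. The module $T^{\otimes m}$ is a K\"unneth summand of the cohomology of $(X^\flat_{\bar\eta})^m$ modulo torsion. Since $b$ is even, $\Sf_m$ acts on it by permuting the factors, without signs.

Call a character $\theta$ of $\pi$ \emph{admissible} if it is given by $\Lc_{\psi(g_0)}\otimes\Lc_{\chi(h_0)}$, where $g_0$ and $h_0$ are rational functions of bounded degree and $\chi$ has bounded order.

\begin{lemma}\label{lem:lift}
Fix $m\ge2d$ and $a\in\Z[\Sf_m]$, and let $\theta$ be admissible. Put $T_1=T^{\otimes d}\otimes\theta^{-1}$, and let $\pi\times\pi$ act on
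\[T^{\otimes m}=T_1\otimes T_1\otimes T^{\otimes(m-2d)}\]
through the first two factors. For $p\gg1$ there is a bounded $N$ with the following property. If $\Xi\in T^{\otimes m}$ is invariant and killed by $a$ modulo some $\varpi\in\Oc$, then $N\Xi$ is congruent modulo $\varpi$ to an invariant vector killed by $a$.
\end{lemma}
\begin{proof}
We may assume $\varpi\ne0$. Let $f_1:Y_1\to U_s$ be the $d$-fold fibre power of $X^\flat_s$. Equip it with the sheaf $\Lc=\Lc_{\psi(g(x_1)+\dots+g(x_d))}\otimes f_1^*\theta^{-1}$. By Corollary \ref{cor:conductor}, we can remove boundedly many points from $U_s$ so that $\theta$ and the $R^jf_{1*}\Lc[1/\ell]$ are lisse.

Let $\widetilde T_1$ be the lisse sheaf given by the generic stalk of $R^{bd}f_{1*}\Lc$ modulo torsion. It has $T_1$ as a direct summand. The map $R^{bd}f_{1*}\Lc\to\widetilde T_1$ has a torsion kernel and a punctual torsion cokernel. On $H^1(U_s,-)$ it therefore induces a surjection with torsion kernel. By \eqref{eq:leray} and Proposition \ref{prop:torsion}, the torsion of $H^1(U_s,T_1)$ is killed by a bounded integer $N_1$.

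Thus $N_1$ times an invariant of $T_1/\varpi T_1$ lifts to $T_1^\pi$. The submodule $T_1^\pi$ is saturated, so we can apply this to the two factors in turn. We find that $N_1^2\Xi$ is congruent modulo $\varpi$ to some $\Xi'$ in $I=(T^{\otimes m})^{\pi\times\pi}$.

Next let $u\in U_s$ be general, and put
\[Y=Y_1\times Y_1\times(X_u^\flat)^{m-2d},\qquad Z=(X_u^\flat)^m\subset Y.\]
The permutations of $Z$, followed by the inclusion, are morphisms over $\A^1\times\Gm$. By Proposition \ref{prop:torsion}, the torsion in the cokernel of
\[H^{bm}(Y,\Lc)\to H^{bm}(Z,\Lc)\xrightarrow{\ a\ }H^{bm}(Z,\Lc)\]
is killed by a bounded integer $N_2$. Let $\widetilde T$ be $H^{bm}(Z,\Lc)$ modulo torsion, and let $\widetilde I$ be its invariants. By \eqref{eq:leray} and the K\"unneth formula, the image of $H^{bm}(Y,\Lc)$ has finite index in $\widetilde I$. So $\widetilde T/a\widetilde I$ is a quotient of this cokernel by a torsion submodule. Its direct summand $T^{\otimes m}/aI$ therefore has torsion killed by $N_2$.

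Finally, write $a\Xi'=\varpi t$. Then $t$ is torsion modulo $aI$, so $N_2t=a\Xi''$ with $\Xi''\in I$. The vector $N_2\Xi'-\varpi\Xi''$ is as required, with $N=N_1^2N_2$.
\end{proof}

\subsection{One additive character}

\begin{lemma}\label{lem:linear}
Let $K$ be a field of characteristic $0$. Let $\Delta\le\GL_\nu(K)$ act on $\Mat_\nu(K)$ by left multiplication, and let $A$ be its linear span. View exterior powers as spaces of alternating tensors. Let $\xi\in\bigwedge^d\Mat_\nu(K)$ be a nonzero eigenvector of $\Delta$ with $\xi\wedge1=0$.
\begin{enumerate}
\item We have $\dim A\le d$. If equality holds, $\xi$ spans $\bigwedge^dA$.
\item Let $c_r$ be the map on $\Mat_\nu^{\otimes d}\otimes\Mat_\nu^{\otimes d}$ that contracts the first $r$ factors of the two halves by the form $\tr(xy)$, with $c_r=0$ for $r>d$. If $\dim A=d$, then $c_r(\xi\otimes\xi)=0$ if and only if this form has rank less than $r$ on $A$.
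\end{enumerate}
\end{lemma}
\begin{proof}
Applying $\gamma\in\Delta$ to $\xi\wedge1=0$ gives $\xi\wedge\gamma=0$. So $\xi\wedge A=0$, which proves (1). For (2), write $\xi=x_1\wedge\dots\wedge x_d$ with an orthogonal basis of $A$. Up to a nonzero factor,
\[c_r(\xi\otimes\xi)=\sum_{|J|=r}\Big(\prod_{j\in J}\tr(x_j^2)\Big)\,\xi_J\otimes\xi_J,\qquad\text{where }\xi_J=\bigwedge_{j\notin J}x_j.\]
For $r\le d$ the tensors $\xi_J\otimes\xi_J$ are linearly independent.
\end{proof}

\begin{proposition}\label{prop:single}
For a proper family with $U$ open in $\A^1_S$, and $p\gg1$, each $V_\psi$ is uniformly separated.
\end{proposition}
\begin{proof}
Suppose not. Take a sequence of instances with $p_i\to\infty$ such that the $i$-th one is not $i!$-separated. We may assume that the $T_i$ have constant rank $\nu$. Choose bases, and pass to the limit as in Section \ref{subsec:limits}. Let $A_F\subset\Mat_\nu(F)$ and $A_i\subset\Mat_\nu(\overline\Q_{\ell_i})$ be the spans of the groups. Let $d=\dim A_F$, and let $r$ be the rank of the trace form on $A_F$. For almost all $i$ we have $\dim A_i\ge d$.

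Let $\xi$ span $\bigwedge^dA_F$, and let $\theta$ be the character by which $\prod\pi_i$ acts on it. After scaling, $\xi$ is represented by integral tensors $\xi_i$ with one fixed coordinate equal to $1$.

\emph{Step 1: $\theta$ is a limit of admissible characters.} Let $\theta'_i(\gamma)$ be that coordinate of $\gamma\xi_i$. The coordinates of the vectors $\gamma\xi_i-\theta_i'(\gamma)\xi_i$, for $\gamma\in\pi_i$, generate an ideal $(\varpi_i)$. We can take $\varpi_i$ to be one of these coordinates, so the sequence $(\varpi_i)$ is negligible. Modulo $\varpi_i$, the function $\theta'_i$ is a character.

By Corollary \ref{cor:conductor}, it factors through the abelianized fundamental group of $\A^1-\{t_1,\dots,t_k\}$, with $k$ bounded. This group is the product of a pro-$p$ group, generated by the wild inertia groups, and of a free prime-to-$p$ group, with a basis of tame generators $\tau_1,\dots,\tau_k$ at the $t_j$.

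On the first factor, $\theta'_i$ lifts uniquely to a character of $p$-power order. On each wild inertia group, this lift is a product of the characters in Proposition \ref{prop:local}(2). It thus has order dividing $p$, and bounded Swan conductors by Corollary \ref{cor:conductor}. So it is $\Lc_{\psi(g_0)}$ with $g_0$ of bounded degree.

On the second factor, $\theta(\tau_j)$ is a product of eigenvalues of $\tau_j$, so it lies in $\mu_M(F)$ by Proposition \ref{prop:local}(1). Represent it by a sequence of $M$-th roots of unity $z_{ij}$. The assignment $\tau_j\mapsto z_{ij}$ is a character $\Lc_{\chi(h_0)}$ with $\chi^M=1$ and $\deg h_0\le kM$.

Let $\theta_i$ be the product of these two characters, which is admissible. Add the elements $\theta'_i(\tau_j)-z_{ij}$ to the ideal $(\varpi_i)$. Its generator is still negligible, and now $\gamma\xi_i\equiv\theta_i(\gamma)\xi_i\pmod{\varpi_i}$ for all $\gamma\in\pi_i$.

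\emph{Step 2: linear equations.} Let $E_0\subset\Mat_\nu(\Q)^{\otimes d}$ be the space of alternating tensors whose wedge product with $1$ vanishes. Let $E$ be the kernel of $c_{r+1}$ on $E_0\otimes E_0$. It is stable under conjugation by $\SL_\nu$, and $\xi\otimes\xi\in E\otimes F$ by Lemma \ref{lem:linear}(2).

Embed the dual of $\Z^\nu$ in $(\Z^\nu)^{\otimes(\nu-1)}$ as the alternating tensors. This gives an $\SL_\nu$-equivariant embedding
\[\Mat_\nu(\Z)^{\otimes2d}\hookrightarrow(\Z^\nu)^{\otimes m},\qquad m=2d\nu,\]
under which left multiplication becomes the action on the first $2d$ factors. By Schur--Weyl duality, the subrepresentation $E$ is the kernel of some $a\in\Z[\Sf_m]$.

\emph{Step 3: lifting.} The vector $\xi_i\otimes\xi_i$ is primitive. Modulo a negligible sequence, it is killed by $a$ and invariant for the action twisted by $\theta_i$. For almost all $i$, Lemma \ref{lem:lift} therefore gives a nonzero vector of $E\otimes\overline\Q_{\ell_i}$ on which $\pi_i\times\pi_i$ acts by $(\theta_i,\theta_i)$.

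This vector lies in $B_i\otimes B_i$, where $B_i$ is the space of $\theta_i$-eigenvectors in $E_0\otimes\overline\Q_{\ell_i}$. In particular $B_i\ne0$. By Lemma \ref{lem:linear}(1), $\dim A_i=d$ and $B_i=\bigwedge^dA_i$. By Lemma \ref{lem:linear}(2), the trace form has rank at most $r$ on $A_i$. It is nondegenerate by semisimplicity, so $r=d$.

The trace form is thus nondegenerate on $A_F$. This means that there are elements $\gamma_1,\dots,\gamma_d\in\pi_i$ such that $\det(\tr(\gamma_j\gamma_k))$ divides a fixed integer $N$, for almost all $i$. They form a basis of $A_i$. So the discriminant of the image of $\overline\Z_{\ell_i}[\pi_i]$ divides $N$. By Lemma \ref{lem:formal}(1), the $i$-th instance is $N$-separated for almost all $i$. This is a contradiction.
\end{proof}

\subsection{All additive characters}
Apply Proposition \ref{prop:single} to $X\sqcup X$ with the functions $g$ and $ag$, where $a\in\Gm$ is a parameter. We get a bounded $N$ such that every $V_\psi\oplus V_{\psi'}$ is $N$-separated. Multiplying the separating elements over all pairs would cost a power of $N$ that grows with $p$. Wild inertia lets us avoid this.

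Let $W$ be a constituent of $V=\bigoplus_\psi V_\psi$ that is not everywhere tame, and let $\Lambda\subset W$ be a stable lattice. Some wild inertia group acts on $W$ with a nontrivial character $\omega$. Its image in $\GL(V)$ is a finite $p$-group, so the projector on the $\omega$-eigenspace is given by some $\varepsilon\in\Zl[\pi]$. By Proposition \ref{prop:local}(2), $\omega$ occurs in $V_{\psi^a}$ for at most $n$ values of $a$. Hence $\varepsilon$ kills all but at most $n^2$ constituents of $V$.

For each surviving constituent $W'\not\cong W$, multiply $\varepsilon$ by an element that acts as $N$ on $W$ and as $0$ on $W'$. We obtain an element that acts as $N^{n^2}\varepsilon$ on $W$, after scaling, and as $0$ on all other constituents. The nonzero idempotent $\varepsilon$ generates $\End(\Lambda)$ as a two-sided ideal. Multiplying on both sides by elements that act on $W$ through $N\End(\Lambda)$, we get the separation property for $W$ with the constant $N_1=N^{n^2+2}$.

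For each such $W$, take an element that acts as $N_1$ on $W$ and as $0$ elsewhere, and subtract their sum from $N_1$. The result kills these constituents, and acts as $N_1$ on the everywhere tame ones. By Proposition \ref{prop:local}(3), the latter all occur in a single $V_\psi$, which is $N$-separated. So $V$ is $NN_1$-separated. This proves Theorem \ref{thm:sep}, and with it Theorem \ref{thm:main}.\qed

\end{document}
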